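\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Finitely presented virtual fibers]{Finitely presented virtual fibers of $\Out(F_3)$ and $\Aut(F_3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F_3$ be the free group of rank three. We prove that $\Out(F_3)$ and $\Aut(F_3)$ have finite index subgroups that map onto $\Z$ with finitely presented kernel, and that no kernel of this form has type $FP_3(\Q)$. Together with known results in the other ranks, this determines for which $n$ the groups $\Out(F_n)$ and $\Aut(F_n)$ virtually algebraically fiber, and the best finiteness type of a fiber. The fibrations come from an explicit criterion: an integral character of a finite index subgroup of $\Out(F_3)$ has finitely presented kernel as soon as it kills no nontrivial power of a Nielsen automorphism or of a partial conjugation.
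\end{abstract}

\maketitle

\section{Introduction}

A group $\Gamma$ {\em virtually algebraically fibers} if some finite index subgroup $G \leq_f \Gamma$ has a nonzero character $\chi \colon G \to \Z$ with finitely generated kernel. We call such a kernel a {\em virtual fiber} of $\Gamma$. Once virtual fibers exist, the next problem is to decide how good their finiteness properties can be. For the automorphism and outer automorphism groups of the free group $F_n$, $n \geq 2$, both problems have been solved in all ranks but one. The group $\Out(F_2) \cong GL_2(\Z)$ is virtually nonabelian free, so it has no virtual fibers. Kropholler and Walsh \cite{KW22} showed that $\Aut(F_2)$ has virtual fibers, and these are never finitely presented. For $n \geq 4$ both groups have property (T), by \cite{KNO19} for $n=5$, \cite{KKN21} for $n \geq 6$ and \cite{Ni20} for $n=4$, so their finite index subgroups have no nonzero characters.

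In rank three there are many characters: the virtual first Betti number is positive by work of McCool \cite{Mc89}, and Grunewald and Lubotzky \cite{GL09} found virtual epimorphisms onto nonabelian free groups. However, a nonzero character that factors through such an epimorphism has infinitely generated kernel. The purpose of this paper is to settle the case of rank three.

\begin{restatable}{theorem}{mainthm}\label{thm:main}
Let $\Gamma$ be $\Out(F_3)$ or $\Aut(F_3)$. Then $\Gamma$ has a finitely presented virtual fiber, and it has no virtual fiber of type $FP_3(\Q)$.
\end{restatable}

\begin{corollary}
The group $\Out(F_n)$ virtually algebraically fibers if and only if $n=3$, and $\Aut(F_n)$ does if and only if $n \in \{2,3\}$. In both families, a finitely presented virtual fiber exists if and only if $n=3$.
\end{corollary}

We are not aware of an earlier construction of a virtual fiber of either group in rank three, even a finitely generated one. The closest result is due to Vidussi \cite{Vi23}, who uses \cite{KV23} to produce a finitely presented virtual fiber of a subgroup $F_2^2 \rtimes F_2$ of infinite index in $\Out(F_3)$, and analogous subgroups in all ranks. The fibering theorems of Kielak \cite{Ki20} and Fisher \cite{Fi24} apply to virtually RFRS groups, take the vanishing of $L^2$-Betti numbers as input, and beyond finite generation give only homological finiteness properties. We use neither the RFRS property nor $L^2$-invariants. Theorem \ref{thm:main} may also be compared with the fact that the kernel of $\Aut(F_3) \to GL_3(\Z)$ is not finitely presented \cite{KM97}.

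The characters that we use are singled out by a simple condition. Write $F = F_3 = \la a,b,c \ra$ and let $\nu, \tau \in \Out(F)$ be the classes of the automorphisms
\[ \nu \colon a \mapsto ca, \qquad \tau \colon a \mapsto cac^{-1}, \]
both fixing $b$ and $c$. We call the conjugates of $\nu$ {\em Nielsen elements} and the conjugates of $\tau$ {\em partial conjugations}. A character $\chi \colon G \to \Z$ of a subgroup $G \leq_f \Out(F)$ is {\em generic} if $\chi(x^k) \neq 0$ whenever $x$ is a Nielsen element or a partial conjugation, $k \neq 0$ and $x^k \in G$.

\begin{restatable}{theorem}{critthm}\label{thm:crit}
Let $G \leq_f \Out(F_3)$. The kernel of every generic character $\chi \colon G \to \Z$ is finitely presented.
\end{restatable}

In Section \ref{sec:char} we show that, in a sufficiently deep subgroup, all characters outside finitely many hyperplanes are generic. Theorem \ref{thm:crit} is proved in Sections \ref{sec:stab} and \ref{sec:fp}. The standard way to prove a statement of this kind is to act on a simply connected complex so that the character is nonzero on all cell stabilizers, see \cite{Br84,Me97}. Here the natural candidate is a $2$-complex introduced by Hatcher, but its triangles have finite stabilizers. We replace them by triangles stabilized by Nielsen elements. This gives up simple connectivity, but the boundary of each discarded triangle is then invariant, up to homotopy, under a partial conjugation, and this turns out to be enough. Section \ref{sec:sharp} contains the upper bound on the finiteness type.

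\section{Generic characters of $\Out(F_3)$} \label{sec:char}

Automorphisms act on the left, and $\iota_g$ denotes the inner automorphism $x \mapsto gxg^{-1}$. For any basis $x,y,z$ of $F$, the automorphisms that fix $y,z$ and send $x$ to $y^{\pm 1}x$ or $xy^{\pm 1}$ represent Nielsen elements.

To construct generic characters we use the representation of \cite{GL09} attached to a double cover. That Nielsen automorphisms of $F_3$ are detected by virtual characters was already exploited in \cite{Bri11}.

\begin{proposition} \label{prop:generic}
There is a subgroup $G_0 \leq_f \Out(F)$ such that, for every $G \leq_f G_0$, the characters of $G$ that are not generic lie in a finite union of hyperplanes of $H^1(G;\Q)$. In particular, $G$ has generic characters.
\end{proposition}

\begin{proof}
Define $\varepsilon \colon F \to \{\pm 1\}$ by $\varepsilon(a) = \varepsilon(b) = -1$ and $\varepsilon(c) = 1$, and let $\Z_\varepsilon$ be the corresponding $F$-module. A cocycle $u \colon F \to \Z_\varepsilon$ satisfies $u(xy) = u(x) + \varepsilon(x)u(y)$, and is determined by an arbitrary triple $(u(a),u(b),u(c)) \in \Z^3$. The coboundaries are the multiples of $(2,2,0)$. Therefore
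\[ u \longmapsto (u(a)-u(b),\, u(c)) \]
identifies $H^1(F;\Z_\varepsilon)$ modulo torsion with $\Z^2$. The automorphisms that preserve $\varepsilon$ act on this lattice, and $\iota_g$ acts by the sign $\varepsilon(g)$. We obtain a homomorphism
\[ \rho \colon \operatorname{Stab}(\varepsilon) \longrightarrow PGL_2(\Z), \]
where $\operatorname{Stab}(\varepsilon)$ has index $7$ in $\Out(F)$ and contains $\nu$ and $\tau$. As
\[ u(ca) = u(a) + u(c), \qquad u(cac^{-1}) = u(a) + 2u(c), \]
both $\rho(\nu^2)$ and $\rho(\tau)$ are represented by $\left(\begin{smallmatrix} 1 & 2 \\ 0 & 1 \end{smallmatrix}\right)^{\pm 1}$.

The matrices $\left(\begin{smallmatrix} 1 & 2 \\ 0 & 1 \end{smallmatrix}\right)$ and $\left(\begin{smallmatrix} 1 & 0 \\ 2 & 1 \end{smallmatrix}\right)$ freely generate a finite index subgroup of $PGL_2(\Z)$. Let $G_1$ be its preimage under $\rho$, and let $\psi \colon G_1 \to \Z$ be the exponent sum of the first matrix. Then $\psi(\nu^2)$ and $\psi(\tau)$ are nonzero. Let $G_0$ be the normal core of $G_1$ in $\Out(F)$.

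Now let $G \leq_f G_0$. Choose representatives $g_1,\ldots,g_r$ of the cosets $Gg$ in $\Out(F)$, and $m \geq 1$ such that $G$ contains all $m$-th powers. A character $\chi$ of $G$ is generic exactly when the $2r$ numbers
\[ \chi(g_i \nu^m g_i^{-1}), \qquad \chi(g_i \tau^m g_i^{-1}) \]
are nonzero. Each of them is a linear function of $\chi$, which does not vanish at the character $x \mapsto \psi(g_i^{-1} x g_i)$.
\end{proof}

In the rest of this section and in the next two, $\chi \colon G \to \Z$ is a generic character of an arbitrary subgroup $G \leq_f \Out(F)$, and $K = \ker \chi$. The conjugate of a generic character by an element of $\Out(F)$ is a generic character of the conjugate subgroup. Hence a finiteness property of $K \cap \Lambda$, once it is proved for all generic characters, also holds with the subgroup $\Lambda$ replaced by any conjugate.

\begin{lemma} \label{lem:orbits}
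Let $\Lambda \leq \Out(F)$ act on a set $X$ with finitely many orbits. If every point stabilizer contains a Nielsen element or a partial conjugation, then $K \cap \Lambda$ has finitely many orbits on $X$.
\end{lemma}

\begin{proof}
The group $G \cap \Lambda$ has finitely many orbits. The $(K \cap \Lambda)$-orbits contained in the $(G \cap \Lambda)$-orbit of $x$ are in bijection with $\chi(G \cap \Lambda)/\chi(G \cap \Lambda_x)$. This group is finite, because $\chi(G \cap \Lambda_x)$ is a nonzero subgroup of $\Z$.
\end{proof}

We will combine this lemma with the following result of \cite{Br84}.

\begin{theorem}[Brown] \label{thm:brown}
Suppose that a group acts on a simply connected CW complex, permuting the cells with finitely many orbits. If the vertex stabilizers are finitely presented and the edge stabilizers are finitely generated, then the group is finitely presented.
\end{theorem}

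\section{Fibers in the stabilizer of a free factor} \label{sec:stab}

Let $A = \la a,b \ra \leq F$, and let $P \leq \Out(F)$ be the stabilizer of the conjugacy class of $A$. The goal of this section is to show that $K \cap P$ is finitely presented.

We start by recalling the structure of $P$. It is a standard fact that
\begin{equation} \label{eq:basis}
a,b,c' \text{ is a basis of } F \quad \Longleftrightarrow \quad c' \in A c^{\pm 1} A.
\end{equation}
Hence $P$ has a subgroup $P^+$ of index two whose elements are represented by the automorphisms $\Phi$ with
\[ \Phi|_A = \alpha \in \Aut(A), \qquad \Phi(c) = ucv, \quad u,v \in A. \]
As $A$ is its own normalizer, $\Phi$ is unique up to composition with $\iota_g$, $g \in A$. In particular there is exactly one representative with $u = 1$ and exactly one with $v=1$, and each of these two families is closed under composition. Restricting these representatives to $A$ gives a homomorphism
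\[ P^+ \longrightarrow \Aut(A) \times \Aut(A), \qquad [\Phi] \longmapsto (\iota_{u}^{-1}\alpha,\ \iota_v \alpha). \]
It is injective: if both coordinates are trivial, then $\alpha = \iota_u$ and $v = u^{-1}$, so $\Phi = \iota_u$. Its image consists of the pairs whose coordinates agree in $\Out(A)$, and we identify $P^+$ with this image. We get an extension
\[ 1 \longrightarrow N \longrightarrow P^+ \longrightarrow \Out(A) \cong GL_2(\Z) \longrightarrow 1, \qquad N = \Inn(A) \times \Inn(A). \]

Let $t \in \Aut(A)$ be given by $t(a) = a$ and $t(b) = ba$. The pairs $(\iota_a,1)$, $(1,\iota_a)$ and $(t,t)$ are Nielsen elements, represented by $c \mapsto a^{-1}c$, $c \mapsto ca$ and $b \mapsto ba$ respectively. Put
\[ B = N \rtimes \la (t,t) \ra \leq P^+. \]

\begin{lemma} \label{lem:NB}
The group $K \cap N$ is finitely generated, and the group $K \cap B$ is finitely presented.
\end{lemma}

\begin{proof}
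Each factor of $N$ contains a Nielsen element, so $\chi$ is nonzero on its intersection with $G$. We can therefore choose finite index subgroups $N_1,N_2$ of the two factors, contained in $G$, with $\chi(N_1) = \chi(N_2) = d\Z$ for some $d \neq 0$. Write $N_i = \la s_i, S_i \ra$, where $\chi(s_1) = d$, $\chi(s_2) = -d$ and $S_i$ is a finite subset of $K$. The group $K \cap N_i$ is generated by the conjugates of $S_i$ under the powers of $s_i$, or equivalently of $s_1s_2$. It follows that $K \cap (N_1 \times N_2)$ is generated by $s_1s_2$, $S_1$ and $S_2$. This group has finite index in $K \cap N$, which proves the first claim.

For the second, consider $E = \Inn(A) \rtimes \la t \ra \leq \Aut(A)$. Writing $a,b$ for $\iota_a,\iota_b$, we have
\[ E = \la a,b,t \mid tat^{-1} = a,\ tbt^{-1} = ba \ra = \la a,t,b \mid [a,t] = 1,\ b^{-1}tb = at \ra. \]
Thus $E$ is an HNN extension of $\la a,t \ra \cong \Z^2$ with stable letter $b$. Let $\mathcal{T}$ be its Bass--Serre tree. The edges of $\mathcal{T}$ are the cosets of $\la t \ra$, so $\Inn(A)$ permutes them transitively.

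The group $B \leq E \times E$ acts on the simply connected square complex $\mathcal{T} \times \mathcal{T}$. It is transitive on squares, and $(t,t)$ fixes a square pointwise. Hence there are finitely many orbits of cells, and every cell stabilizer contains a Nielsen element. By Lemma \ref{lem:orbits}, $K \cap B$ has finitely many orbits of cells. All cell stabilizers embed in $\Z^2 \times \Z^2$, so Theorem \ref{thm:brown} applies.
\end{proof}

\begin{proposition} \label{prop:vertex}
The group $K \cap P$ is finitely presented.
\end{proposition}

\begin{proof}
Let $P^+$ act through $GL_2(\Z)$ on the Farey complex, the simply connected $2$-complex whose vertices are the primitive vectors of $\Z^2$ up to sign. There is one orbit of cells in each dimension. In $GL_2(\Z)$, edge stabilizers are finite, and the stabilizer of the class of $a$ contains the image of $\la t \ra$ with finite index. So in $P^+$ every cell stabilizer contains $N$, every edge stabilizer contains $N$ with finite index, and every vertex stabilizer contains a conjugate of $B$ with finite index.

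By Lemma \ref{lem:orbits}, $K \cap P^+$ has finitely many orbits of cells. By Lemma \ref{lem:NB}, its edge stabilizers are finitely generated and its vertex stabilizers are finitely presented. Theorem \ref{thm:brown} shows that $K \cap P^+$, and hence $K \cap P$, is finitely presented.
\end{proof}

\begin{remark}
The subgroup $F_2^2 \rtimes F_2$ studied in \cite{Vi23} has finite index in $P$, so the existence of some finitely presented virtual fiber of $P$ is known. We need the explicit condition in Proposition \ref{prop:vertex} because a single character has to work on all conjugates of $P$.
\end{remark}

\section{Finitely presented fibers of $\Out(F_3)$} \label{sec:fp}

In this section $\la x,y \ra$ stands for the conjugacy class of the subgroup generated by $x$ and $y$. We consider simplicial complexes whose vertices are the conjugacy classes of rank two free factors of $F$. To an ordered basis $x,y,z$ we associate two triangles,
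\begin{align*}
\Delta(x,y,z) &= \{ \la y,z \ra,\ \la x,y \ra,\ \la x,z \ra \}, \\
\Theta(x,y,z) &= \{ \la y,z \ra,\ \la x,y \ra,\ \la zxz^{-1},y \ra \}.
\end{align*}
Let $X$ be the union of all triangles $\Delta(x,y,z)$, and let $Y$ be the union of all triangles $\Theta(x,y,z)$. The group $\Out(F)$ acts on both complexes, transitively on vertices and on triangles.

The complex $X$ is a familiar one. The simplices of the sphere complex of $\#_3 (S^1 \times S^2)$ correspond to the free splittings of $F$, with faces given by collapsing edges (see \cite{AS11}). By (\ref{eq:basis}), a splitting whose quotient graph is a single loop is determined by the conjugacy class of its vertex group. Under this correspondence $X$ is the complex of splittings whose quotient graph is a rose, that is, of sphere systems with connected complement. Hatcher proved that the complex of sphere systems with connected complement in $\#_n (S^1 \times S^2)$ is $(n-2)$-connected, see \cite[Section 3]{Ha95} and also \cite[Section 3]{HW10}. For $n=3$ this reads as follows.

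\begin{theorem}[Hatcher] \label{thm:hatcher}
The complex $X$ is simply connected.
\end{theorem}

Every edge of $X$ has the form $\{\la y,z \ra, \la x,y \ra\}$ for some basis, so it belongs to $Y$. In particular $Y$ is connected, and it contains the oriented boundary of $\Delta(x,y,z)$, namely the loop
\[ \ell(x,y,z) \colon \quad \la y,z \ra \longrightarrow \la x,y \ra \longrightarrow \la x,z \ra \longrightarrow \la y,z \ra. \]
Let $\mathcal{C}$ be the set of free homotopy classes in $Y$ of these loops. We regard its elements as conjugacy classes in $\pi_1(Y)$.

\begin{lemma} \label{lem:loops}
The conjugacy classes in $\mathcal{C}$ generate $\pi_1(Y)$, and $K$ has finitely many orbits on $\mathcal{C}$.
\end{lemma}

\begin{proof}
Two of the edges of $\Theta(x,y,z)$ lie in $X$: the edge $\{\la y,z \ra, \la x,y \ra\}$ belongs to $\Delta(x,y,z)$, and the edge $\{\la y,z \ra, \la zxz^{-1},y \ra\}$ belongs to $\Delta(zxz^{-1},y,z)$. So every edge of $X \cup Y$ is homotopic, relative to its endpoints, to a path in $X$. By Theorem \ref{thm:hatcher}, $X \cup Y$ is simply connected. As it is obtained from $Y$ by filling in the loops $\ell(x,y,z)$, the first claim follows.

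The partial conjugation $\tau$ fixes the vertices $\la b,c \ra$ and $\la a,c \ra$, and sends $\la a,b \ra$ to $\la cac^{-1},b \ra$. Since $\la c^{-1}bc,a \ra = \la cac^{-1},b \ra$, the complex $Y$ contains the two triangles
\begin{align*}
\Theta(a,b,c) &= \{ \la b,c \ra,\ \la a,b \ra,\ \la cac^{-1},b \ra \}, \\
\Theta(b,a,c^{-1}) &= \{ \la a,c \ra,\ \la a,b \ra,\ \la cac^{-1},b \ra \}.
\end{align*}
They give a homotopy between the path from $\la b,c \ra$ to $\la a,c \ra$ through $\la a,b \ra$ and the path with the same endpoints through $\la cac^{-1},b \ra$. Hence $\tau$ fixes the homotopy class of $\ell(a,b,c)$. The group $\Out(F)$ is transitive on $\mathcal{C}$, so the second claim follows from Lemma \ref{lem:orbits}.
\end{proof}

\begin{lemma} \label{lem:action}
The group $K$ acts on $Y$ with finitely many orbits of cells, finitely presented vertex stabilizers and finitely generated edge stabilizers.
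\end{lemma}

\begin{proof}
The Nielsen element $c \mapsto bc$ fixes the three vertices of $\Theta(a,b,c)$. Every cell of $Y$ is a face of a translate of this triangle, so Lemma \ref{lem:orbits} gives the first claim. The second is Proposition \ref{prop:vertex}.

Up to the action of $\Out(F)$, an edge of $Y$ is either $\{\la b,c \ra, \la a,b \ra\}$ or $\{\la a,b \ra, \la cac^{-1},b \ra\}$. Both are edges of the sphere complex. The first is the splitting whose quotient graph is a rose with two petals, with vertex group generated by $b$. The second is the splitting whose quotient graph is a circle with two vertices, with vertex groups generated by $a$ and by $b$. When the vertex groups of a free splitting are infinite cyclic, its stabilizer in $\Out(F)$ contains the group of twists with finite index, and the group of twists is a quotient of a finite product of copies of the vertex groups \cite[Sections 2--4]{Le05}. So the edge stabilizers in $\Out(F)$ are finitely generated and virtually abelian, and all their subgroups are finitely generated.
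\end{proof}

We can now prove the criterion stated in the introduction.

\critthm*

\begin{proof}
Let $\widetilde{Y}$ be the universal cover of $Y$, and let $\widetilde{K}$ be the group of pairs consisting of an element of $K$ and a lift of its action to $\widetilde{Y}$. There is an extension
\[ 1 \longrightarrow \pi_1(Y) \longrightarrow \widetilde{K} \longrightarrow K \longrightarrow 1. \]
The $\widetilde{K}$-orbits of cells of $\widetilde{Y}$ correspond to the $K$-orbits of cells of $Y$, and the stabilizer of a cell of $\widetilde{Y}$ maps isomorphically onto the stabilizer of its image. By Lemma \ref{lem:action} and Theorem \ref{thm:brown}, $\widetilde{K}$ is finitely presented.

Conjugation in $\widetilde{K}$ induces an action of $K$ on the conjugacy classes of $\pi_1(Y)$, which is its action on free homotopy classes of loops. By Lemma \ref{lem:loops}, $\pi_1(Y)$ is therefore the normal closure in $\widetilde{K}$ of finitely many elements. Hence $K = \widetilde{K}/\pi_1(Y)$ is finitely presented.
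\end{proof}

\section{Characters of $\Aut(F_3)$ and the upper bound} \label{sec:sharp}

For $\Out(F)$, the upper bound in Theorem \ref{thm:main} is an Euler characteristic argument. To transfer it to $\Aut(F)$ we show that this group has no further virtual characters.

\begin{proposition} \label{prop:inner}
Let $G \leq_f \Aut(F)$. Every character $\chi \colon G \to \Z$ vanishes on $G \cap \Inn(F)$.
\end{proposition}

This is a statement about invariant {\em cohomology} classes of finite covers of a rose. The corresponding statement about homology classes is a theorem of Farb and Hensel \cite{FH17}. We give a direct proof, whose second step is close in spirit to the study of lifts of curves and pairs of pants in \cite{BPS24}.

\begin{proof}
Since $\Z$ is torsion-free, we may replace $G$ by its normal core. Then $H = \{h \in F \mid \iota_h \in G\}$ is a characteristic subgroup of finite index in $F$. The homomorphism $\phi \colon H \to \Z$ defined by $\phi(h) = \chi(\iota_h)$ satisfies $\phi \circ \alpha = \phi$ for all $\alpha \in G$. We have to show that $\phi = 0$.

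\smallskip
{\em Step 1: $\phi$ vanishes on $H \cap A$ for every rank two free factor $A$.}

Choose the basis $a,b,c$ so that $A$ is generated by $a$ and $b$, and put $Q = F/H$. For $w \in H$ define
\[ f_w \colon Q \to \R, \qquad f_w(xH) = \phi(xwx^{-1}). \]
Let $U$ be the real span of the functions $f_w$ with $w \in H \cap A$. As $f_w(qy) = f_{ywy^{-1}}(q)$ for $y \in F$, the space $U$ is invariant under right translation by $A$.

We view $H$ as the fundamental group of the Cayley graph of $Q$ with respect to $a,b,c$. Given $w \in H \cap A$, choose $m \geq 1$ such that the automorphism $\alpha$ that fixes $a,b$ and sends $c$ to $w^mc$ lies in $G$. The loop $\alpha(h)$ is obtained from the loop $h$ by replacing each edge labeled $c$ with the closed path labeled $w^m$ at its initial vertex, followed by that edge. So $\phi(\alpha(h)) - \phi(h)$ is $m$ times the value on $h$ of the cochain that equals $f_w(q)$ on the $c$-edge starting at $q$ and vanishes on the other edges. This cochain thus vanishes on all loops, hence it is a coboundary. By linearity, every $f \in U$ has the form
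\[ f(q) = g(qc) - g(q) \]
for a function $g \colon Q \to \R$ that is invariant under right translation by $A$. Summing over $Q$, we get
\begin{equation} \label{eq:sums}
\sum_{q} f(q) = 0, \qquad \sum_q f(q)^2 = -2 \sum_q f(q)g(q).
\end{equation}
By the second identity, an element of $U$ that is orthogonal to all $A$-invariant functions is zero. This applies to the difference between any $f \in U$ and the average of its right $A$-translates. Therefore all elements of $U$ are $A$-invariant.

Let $d = |Q|$. The argument above applies as well to the free factor generated by $a$ and $c$, so $f_{a^d}$ is invariant under right translation by $a$, $b$ and $c$. It is then constant, and it vanishes by the first identity in (\ref{eq:sums}). Thus $\phi(a^d) = 0$, and in the same way $\phi(b^d) = 0$. The $A$-invariance of the elements of $U$ also says that $\phi|_{H \cap A}$ is invariant under conjugation by $A$. As $H \cap A$ is normal of finite index in $A$, this restriction extends to a homomorphism $A \to \R$. The extension vanishes on $a^d$ and $b^d$, so it is zero.

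\smallskip
{\em Step 2: $\phi = 0$.}

Identify $F$ with $\pi_1(S,s)$, where $S$ is a sphere with four punctures and peripheral elements $a,b,c,(abc)^{-1}$. Let $\Sigma$ be the closed surface obtained by filling in the punctures of the cover of $S$ associated with $H$. Peripheral elements lie in rank two free factors, so by Step 1 the homomorphism $\phi$ comes from a class in $H^1(\Sigma;\Q)$. Let $v \in H_1(\Sigma;\Q)$ be its Poincar\'e dual.

Let $\gamma \subset S \setminus \{s\}$ be a simple closed curve freely homotopic to $ab$, and let $\gamma_1,\ldots,\gamma_r \subset \Sigma$ be the components of its preimage. The two sides of $\gamma$ carry, up to conjugacy, the free factors generated by $a,b$ and by $ab,c$. By Step 1, $\phi$ vanishes on the homology of each component of $\Sigma \setminus \bigcup \gamma_i$. Hence $v$ lies in the span $L$ of the classes $[\gamma_i]$.

The pure mapping class group $M$ of $(S,s)$ is the fundamental group of the moduli space $\mathcal{M}_{0,5}$. It acts on $F$ by automorphisms, and hence on $H$ and on $H_1(\Sigma;\Q)$. The last action is the monodromy of a smooth projective family of curves over $\mathcal{M}_{0,5}$: the universal four-punctured sphere over $\mathcal{M}_{0,5}$ has fundamental group $F \rtimes M$, and one compactifies fiberwise its finite cover associated with $H \rtimes M$. By Deligne's theorem \cite[Th\'eor\`eme 4.2.6]{De71}, the monodromy on the rational cohomology of a smooth projective family over a smooth complex variety is semisimple. So the normal finite index subgroup $M' \leq M$ of elements that act on $F$ through $G$ also acts semisimply. Write
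\[ H_1(\Sigma;\Q) = I \oplus W, \]
where $I$ is the space of $M'$-invariant vectors and $W$ is an invariant complement. As $M'$ preserves $\phi$ and the intersection form, $v \in I$.

A positive power of the Dehn twist about $\gamma$ lies in $M'$ and lifts to the $k$-th power of the product of the Dehn twists about the $\gamma_i$, for some $k \geq 1$. Its action $T$ on homology satisfies
\[ (T-1)x = \pm k \sum_i (x \cdot \gamma_i) [\gamma_i], \qquad x \cdot (T-1)x = \pm k \sum_i (x \cdot \gamma_i)^2. \]
Thus $T-1$ has kernel $L^{\perp}$ and image contained in $L$, and a dimension count shows that the image equals $L$. On the other hand, this image is contained in $W$. We conclude that $v \in I \cap W = 0$.
\end{proof}

All the ingredients of the main theorem are now in place.

\mainthm*

\begin{proof}
By Proposition \ref{prop:generic} and Theorem \ref{thm:crit}, $\Out(F)$ has a finitely presented virtual fiber. Its preimage in $\Aut(F)$ is an extension of a finitely presented group with kernel $\Inn(F) \cong F$, so it is a finitely presented virtual fiber of $\Aut(F)$.

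Suppose that $G \leq_f \Out(F)$ has a nonzero character whose kernel $K$ has type $FP_3(\Q)$. Passing to a finite index subgroup, we may assume that $G$ is torsion-free, so that it has a finite $3$-dimensional classifying space \cite{CV86}. Then $H_i(K;\Q)$ is finite dimensional for $i \leq 3$ and zero for $i > 3$. The Wang sequence of $G = K \rtimes \Z$ shows that $G$ has Euler characteristic zero. This is a contradiction, since $\Out(F)$ has rational Euler characteristic $-1/48$ by \cite{SV87}.

Finally, let $K$ be a virtual fiber of $\Aut(F)$. By Proposition \ref{prop:inner}, $H = K \cap \Inn(F)$ is a finitely generated free group and $K/H$ is a virtual fiber of $\Out(F)$. The quotient of a group of type $FP_3(\Q)$ by a normal subgroup of type $FP_\infty$ has type $FP_3(\Q)$, see \cite[Proposition 2.7]{Bi81}. By the previous paragraph, $K$ does not have type $FP_3(\Q)$.
\end{proof}

\begin{remarks}
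\begin{enumerate}
\item For every $G \leq_f G_0$, the generic characters are dense in the character sphere of $G$. Theorem \ref{thm:crit} therefore shows that the Bieri--Neumann--Strebel--Renz invariant $\Sigma^2(G)$ is dense.
\item If $\chi \colon G \to \Z$ is generic and surjective, the subgroups $\chi^{-1}(k\Z) \cong K \rtimes \Z$ have presentations in which the numbers of generators and relators do not depend on $k$. So every finite index subgroup of $\Out(F_3)$ contains subgroups of arbitrarily large finite index with a bounded number of generators and relators.
\end{enumerate}
\end{remarks}

\end{document}
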